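\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ball}{\mathscr{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dz}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A characterization of magnetic Hardy weights in the plane}
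\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all integral weights for which a two-dimensional magnetic Dirichlet
form satisfies a Hardy inequality, and the best constant up to an absolute factor.
The vector potential is only assumed to be locally integrable. The weights are
those of a non-magnetic form with an explicit potential, built from the fluxes of
the field through triangles. In particular, the inequalities of Kova\v{r}\'{\i}k
and Rossaro hold, with an additional term, for every field that admits a Hardy
inequality at all. We also obtain two-sided bounds on the number of negative
eigenvalues of magnetic Schr\"odinger operators.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{\bf The background}
The Dirichlet integral in $\R^2$ admits no Hardy inequality. Laptev and Weidl
\cite{lw} discovered that a magnetic field $B=\curl A$ can restore one:
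\begin{equation}\label{generic}
\int_{\R^2}|(i\nabla+A)u|^2\,dx\ \ge\ h\int_{\R^2}\rho\,|u|^2\,dx,\qquad h>0 .
\end{equation}
We call $\rho\ge0$ a {\it Hardy weight} if \eqref{generic} holds for some $h>0$.
Let $r=|x|$, and let $2\pi\beta(r)$ be the circulation of $A$ along the circle of
radius $r$ about the origin. The argument of \cite{lw} gives \eqref{generic} with
$h=1$ and $\rho=\dist(\beta(r),\Z)^2/r^2$. Further weights were found in
\cite{weidl,bls,ck,fk}. For recent results on Aharonov-Bohm and other homogeneous
potentials see \cite{sur,cz}.

The work closest to ours is that of Kova\v{r}\'{\i}k and Rossaro \cite{kr}.
Extending an observation of \cite{cfkp}, they proved that
\begin{equation}\label{rho0}
\rho_0(x)=\frac{1}{r^2(1+\log^2r)}
\end{equation}
is a Hardy weight whenever $0\neq B\in L^p_\loc(\R^2)$ with $p>1$
\cite[Thm.~1.1]{kr}. For a class of locally integrable fields with an isolated
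singularity at the origin they obtained the weight $\rho_0+\beta(r)^2/r^2$ near
that point \cite[Thm.~1.7]{kr}. They also showed that the power of the logarithm
in \eqref{rho0} cannot be lowered in general.

Each of these results exhibits particular weights for particular fields. Here we
describe {\it all} Hardy weights of {\it every} field. To do so we replace the
field by a scalar potential $W_B$ at the cost of absolute constants only.

Effective potentials have been used before. Lower bounds of Fefferman-Phong type
are known under structural conditions on $B$, see \cite{shen,poggi}. For general
fields, Kondratiev, Maz'ya and Shubin \cite{kms1,kms2} gave capacitary criteria
for strict positivity and for discreteness of the spectrum. Their criteria involve
local magnetic ground state energies or an optimization over gauges. The potential
$W_B$ is instead given by a formula in the fluxes of $B$.

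\subsubsection*{\bf Notation}
We write $X\lesssim Y$ if $X\le CY$ with an {\it absolute} constant $C$, and
$X\asymp Y$ if $X\lesssim Y\lesssim X$. The open disc with center $x$ and radius
$R$ is $\ball(x,R)$, and $\ball_R=\ball(0,R)$. We put $\dz{t}=\dist(t,\Z)$ and
$\nabla_A=\nabla-iA$, so that $|\nabla_Au|=|(i\nabla+A)u|$. Integrals without a
domain are taken over the whole space.

\subsection{\bf Main results}
Our only standing assumption is
$$
A\in L^1_\loc(\R^2;\R^2).
$$
The field $B=\curl A$ is a distribution, and it can be any real Radon measure. Let
$$
Q_A[u]=\int|\nabla_Au|^2\,dx,\qquad
d(Q_A)=\big\{u\in L^2(\R^2):\ Au\in L^1_\loc,\ \nabla_Au\in L^2\big\}.
$$
The same notation is used for $\C^m$-valued functions. For an oriented polygon $T$
we set $\beta(T)=\frac1{2\pi}\oint_{\partial T}A$. If $T(x,y,z)$ is the triangle
with vertices $x,y,z$, then $\beta(T(x,y,z))$ is defined for almost all $(x,y,z)$
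and depends only on $B$, see Section \ref{sec-lower}. When $B$ is a measure, it is
the flux of $B$ through the triangle divided by $\pm2\pi$. We define
\begin{equation}\label{W}
W_B(x)=\iint\frac{\dz{\beta(T(x,y,z))}^2}{\big(|y-x|^2+|z-x|^2\big)^{3}}\ dy\,dz ,
\qquad \gamma_B=\int\min\{W_B,\rho_0\}\,dx .
\end{equation}

\begin{theorem}[\bf Hardy inequality for arbitrary fields]\label{thm-hardy}
There is an absolute constant $c>0$ such that for all $u\in d(Q_A)$
\begin{equation}\label{hardy}
Q_A[u]\ \ge\ c\int\Big(\gamma_B\,\rho_0+\frac{\dz{\beta(r)}^2}{r^2}+W_B\Big)|u|^2\,dx .
\end{equation}
If $\gamma_B=0$, then every Hardy weight vanishes almost everywhere. If $B$ is a
Radon measure, then $\gamma_B=0$ if and only if $B$ is a locally finite sum
$2\pi\sum_pn_p\delta_p$ with $n_p\in\Z$.
\end{theorem}

\begin{remark}
If $0\ne B\in L^1_\loc(\R^2)$, then $\gamma_B>0$ and $\dz{\beta(r)}=|\beta(r)|$
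for small $r$. Hence Theorem \ref{thm-hardy} contains Theorems 1.1 and 1.7 of
\cite{kr}. It removes their hypotheses on $B$ and makes the dependence of the
constant on $B$ explicit.
\end{remark}

The term $W_B$ accounts for every other Hardy inequality as well. Let
$$
\E_B[f]=\int\big(|\nabla f|^2+W_B|f|^2\big)dx,\quad
d(\E_B)=\big\{f\in H^1(\R^2):\ Af\in L^1_\loc,\ \E_B[f]<\infty\big\},
$$
and for a measurable set $E\subset\R^2$ let
$$
\capa_B(E)=\inf\big\{\E_B[f]:\ f\in d(\E_B),\ |f|\ge1\text{ a.e. on }E\big\}.
$$

\begin{theorem}[\bf Characterization of Hardy weights]\label{thm-all}
Let $\rho\ge0$ be measurable. Denote by $h_1,h_2,h_3\in[0,\infty]$ the largest
constants for which
$$
Q_A[u]\ge h_1\int\rho|u|^2dx,\qquad \E_B[f]\ge h_2\int\rho|f|^2dx,\qquad
\capa_B(E)\ge h_3\int_E\rho\,dx
$$
hold for all $u\in d(Q_A)$, all $f\in d(\E_B)$ and all measurable $E$,
respectively. Then
$$
h_1\asymp h_2\asymp h_3 .
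$$
In particular, $\rho$ is a Hardy weight if and only if $h_3>0$.
\end{theorem}

Both theorems follow from a comparison of the two forms. Its first part
strengthens the diamagnetic inequality, and its second part is a converse.

\begin{theorem}[\bf Comparison of the forms]\label{thm-comp}
\
\begin{enumerate}
\item If $u\in d(Q_A)$, then $|u|\in d(\E_B)$ and $\E_B[\,|u|\,]\le9000\,Q_A[u]$.
\item If $0\le f\in d(\E_B)$, then there exist $u_1,u_2\in d(Q_A)$ such that
$$
|u_1|^2+|u_2|^2=f^2\qquad\text{and}\qquad Q_A[u_1]+Q_A[u_2]\lesssim\E_B[f].
$$
\end{enumerate}
\end{theorem}

\begin{remark}[\bf Optimality]
Part (2) fails with one function in place of two, see Remark \ref{rem-two}. For
every field considered in \cite{kr}, no Hardy weight exceeds $\rho_0+W_B$ by a
factor which tends to infinity at zero or at infinity, see Corollary
\ref{cor-opt}. The weight $\rho_0+\beta(r)^2/r^2$ does not have this property,
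see Example 3 in Section \ref{sec-examples}. We make no claim that our absolute
constants are sharp.
\end{remark}

\begin{remark}[\bf Form domains]
The condition $Af\in L^1_\loc$ is automatic for $f\in H^1(\R^2)$ if $f$ is bounded
or if $A\in L^p_\loc$ with $p>1$. By truncation, it does not affect $h_2$ or
$\capa_B$. If $A\in L^2_\loc(\R^2\setminus\{0\})$, then
$C_0^\infty(\R^2\setminus\{0\})$ is dense in $d(Q_A)$: one replaces $u$ by
$u\min\{1,n/|u|\}$, cuts off at infinity and logarithmically at zero, and
mollifies. Hence $h_1$ is also the best constant on the domains used in \cite{kr}.
\end{remark}

\subsubsection*{\bf Outline of the paper}
The two parts of Theorem \ref{thm-comp} are proved in Sections \ref{sec-lower} and
\ref{sec-upper}. Section \ref{sec-weights} contains the proofs of Theorems
\ref{thm-hardy} and \ref{thm-all} and some examples. In Section \ref{sec-eigen} we
compare the numbers of negative eigenvalues associated with $Q_A$ and $\E_B$.

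\section{\bf The lower bound}\label{sec-lower}

We first recall why line integrals make sense. For a disc $D$ and a Borel function
$g\ge0$, a change of variables in $x$ for $t\le\frac12$ and in $y$ for
$t\ge\frac12$ gives
\begin{equation}\label{segments}
\int_D\int_D\int_0^1g(x+t(y-x))\,dt\,dx\,dy\le4|D|\int_Dg\,dx .
\end{equation}
So $A$ is integrable along almost every segment $[x,y]$. Now let
$u\in W^{1,1}_\loc$. We approximate $u$ by mollification, apply \eqref{segments}
and pass to a subsequence. This shows that for almost all $(x,y)$ the restriction
of $u$ to $[x,y]$ has an absolutely continuous representative, with end values
$u(x)$, $u(y)$ and with derivative given by $\nabla u$.

Two potentials of the same field differ by the gradient of a $W^{1,1}_\loc$
function. Hence $W_B$ depends only on $B$. If $B$ is a measure, then
$|B|(\partial T)=0$ for almost every triangle $T$, and mollification gives
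$2\pi\beta(T)=\pm B(T)$ for almost every $T$.

Write $(y-x,z-x)=\tau\omega$ with $\tau>0$ and $\omega\in\Sph^3$. On the set of
triangles we use the measure
$$
d\nu=\tau^{-6}\,dx\,dy\,dz=\tau^{-3}\,dx\,d\tau\,d\omega,\qquad|\Sph^3|=2\pi^2 .
$$
The second estimate below is a relative of the weak type bounds in \cite{nguyen}.

\begin{lemma}\label{lem-triangles}
For $X\in L^2(\R^2;\R^2)$ and $0\le g\in L^2(\R^2)$ we have
\begin{align}
\int\Big|\oint_{\partial T}X\Big|^2d\nu(T)&\le\pi^3\|X\|_2^2,\label{strong}\\
\nu\Big\{T:\ \int_{\partial T}g\,ds\ge1\Big\}&\le72\pi^2\|g\|_2^2 .\label{weak}
\end{align}
\end{lemma}

\begin{proof}
Let $T_\omega$ be the triangle with $x=0$ and $\tau=1$, so that $T=x+\tau T_\omega$
and $|T_\omega|\le\frac14$. We use $\hat g(\xi)=\int e^{-ix\cdot\xi}g\,dx$. For
fixed $\tau$ and $\omega$, the function $x\mapsto\oint_{\partial T}X$ is the
convolution of $\pm\curl X$ with $\one_{-\tau T_\omega}$. By the Plancherel
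theorem the left side of \eqref{strong} is at most $\|X\|_2^2\sup_{\xi\ne0}m(\xi)$,
where
$$
m(\xi)=\int_{\Sph^3}\int_0^\infty|\xi|^2\,|\hat\one_{T_\omega}(\tau\xi)|^2\,\tau\,d\tau\,d\omega .
$$
The measure $d\omega$ is invariant under rotations of $T_\omega$ about the origin.
We may therefore average over the direction of $\xi$, which gives
$$
m(\xi)=\frac1{2\pi}\int_{\Sph^3}\|\hat\one_{T_\omega}\|_2^2\,d\omega
=2\pi\int_{\Sph^3}|T_\omega|\,d\omega\le\pi^3 .
$$
To prove \eqref{weak}, note that the perimeter of $T$ is at most $3\tau$. If
$\int_{\partial T}g\,ds\ge1$, then the part of $\partial T$ where $g>1/(6\tau)$
contributes at least $\frac12$. By the Markov inequality in the variable $x$, the
left side of \eqref{weak} is at most
\[
2\pi^2\int_0^\infty6\tau\int_{\{g>1/(6\tau)\}}g\,dx\ \frac{d\tau}{\tau^3}
=72\pi^2\|g\|_2^2 .\qedhere
\]
\end{proof}

We shall use Maz'ya's decomposition into dyadic level sets \cite{mazya} several
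times. Given $f\ge0$ and $n\in\Z$, put
\begin{equation}\label{levels}
E_n=\{2^n<f\le2^{n+1}\},\qquad G_n=\{2^{n-1}<f<2^{n+2}\}.
\end{equation}
Each point lies in at most three of the sets $G_n$.

\begin{proof}[\bf Proof of Theorem \ref{thm-comp}(1)]
Let $u\in d(Q_A)$ and $f=|u|$. Then $u\in W^{1,1}_\loc$ and
$f\nabla f=\operatorname{Re}(\bar u\nabla_Au)$, so that
$|\nabla f|\le|\nabla_Au|$. Define
$$
X_n=\frac{\operatorname{Im}(\bar u\,\nabla_Au)}{|u|^2}\,\one_{G_n},\qquad
g_n=2^{1-n}|\nabla_Au|\,\one_{G_n}.
$$
Then $|X_n|\le g_n$. For almost every triangle $T=T(x,y,z)$ with $x\in E_n$, the
function $u$ is absolutely continuous on the closed curve $\partial T$ and takes
the value $u(x)$ at $x$. There are two cases.

If $2^{n-1}<|u|<2^{n+2}$ on all of $\partial T$, then
$X_n=\operatorname{Im}(\nabla u/u)-A$ there. The circulation of the first term
belongs to $2\pi\Z$. Hence $2\pi\dz{\beta(T)}\le|\oint_{\partial T}X_n|$.

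Otherwise we follow $\partial T$ from $x$ until $|u|$ first leaves the interval
$(2^{n-1},2^{n+2})$. On this arc $|u|$ changes by at least $2^{n-1}$, and its
derivative is bounded by $|\nabla_Au|$. Hence $\int_{\partial T}g_n\,ds\ge1$.

Since $\dz{\cdot}\le\frac12$, Lemma \ref{lem-triangles} yields
$$
\int_{E_n}W_Bf^2\,dx\le4^{n+1}\Big(\frac\pi4+18\pi^2\Big)\|g_n\|_2^2
\le16\cdot179\int_{G_n}|\nabla_Au|^2\,dx .
$$
Summing over $n$ we get $\E_B[f]\le(1+48\cdot179)\,Q_A[u]\le9000\,Q_A[u]$.
\end{proof}

\section{\bf Test functions with prescribed modulus}\label{sec-upper}

To prove Theorem \ref{thm-comp}(2) we reduce the fluxes through the squares of a
dyadic grid modulo $\Z$. The reduced fluxes are additive up to integer defects,
which are analogous to the monopoles of lattice gauge theory \cite{dt}. The
additive part is represented by a vector potential controlled by $W_B$. Each defect
is absorbed by a unit vector field with values in $\C^2$, in the spirit of
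\cite{nr}.

\subsection{Two general facts}

\begin{lemma}\label{lem-compact}
Let $0\le f\in L^2(\R^2)$ with $Af\in L^1_\loc$, and let $A_j\in L^1_\loc$ satisfy
$(A_j-A)f\to0$ in $L^1_\loc$. Suppose that $u_j\in d(Q_{A_j})$ are $\C^2$-valued,
$|u_j|\le f$ and $Q_{A_j}[u_j]\le M$. Then a subsequence converges almost
everywhere to some $u\in d(Q_A)$ with $Q_A[u]\le M$.
\end{lemma}

\begin{proof}
The gradients $\nabla u_j=\nabla_{A_j}u_j+iA_ju_j$ are bounded in $L^1_\loc$. By
the Rellich theorem a subsequence converges in $L^1_\loc$ and almost everywhere to
some $u$. By dominated convergence $A_ju_j\to Au$ in $L^1_\loc$. Thus
$\nabla_{A_j}u_j\to\nabla_Au$ as distributions, and hence weakly in $L^2$.
\end{proof}

For $\eps>0$ and $\zeta\in\C^2$ let $P_\eps(\zeta)=\zeta/(|\zeta|^2+\eps)^{1/2}$.
The real differential of $P_\eps$ at $\zeta$ has norm at most
$(|\zeta|^2+\eps)^{-1/2}$, and it maps $i\zeta$ to $iP_\eps(\zeta)$. By the chain
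rule,
\begin{equation}\label{chain}
|\nabla_AP_\eps(v)|\le\frac{|\nabla_Av|}{(|v|^2+\eps)^{1/2}}\qquad
\text{a.e., for }v\in W^{1,1}_\loc .
\end{equation}

\subsection{Random grids}
We use the random dyadic grids of \cite{ntv}, with an additional rotation and
dilation. Let $s\in[1,2)$ have the law $ds/(s\log2)$, let $R\in SO(2)$ be uniform,
and let $\omega_j$, $j\in\Z$, be uniform in $\{0,1\}^2$, all independent. The grid
$\G_k$ consists of the squares
$$
S=sR\Big(2^k\big(m+[0,1)^2\big)+\sum_{j<k}2^j\omega_j\Big),\qquad m\in\Z^2,
$$
of side $\ell_S=\ell_k=s2^k$. We denote the center of $S$ by $c_S$ and put
$S^*=\ball(c_S,3\ell_S)$. Given $s$ and $R$, the shift of $\G_k$ is uniformly
distributed. Hence
\begin{equation}\label{uniform}
\Ex\Big[\sum_{S\in\G_k}F(c_S)\,\Big|\,s,R\Big]=\ell_k^{-2}\int F\,dx,\qquad F\ge0 .
\end{equation}
The grid $\G_k$ is measurable with respect to the $\sigma$-algebra $\mathfrak F_k$
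generated by $s$, $R$ and $(\omega_j)_{j<k}$. Each $S\in\G_k$ has a parent
$\hat S\in\G_{k+1}$. It satisfies $\hat S\subset S^*$ and
$c_{\hat S}=c_S+\frac12\ell_kR\,e(S)$ with $e(S)\in\{\pm1\}^2$. Given
$\mathfrak F_k$, the vector $e(S)$ is uniformly distributed.

By \eqref{uniform}, almost surely $A$ is integrable on the sides of all squares.
We orient the squares counterclockwise and write
$$
\beta(S)=n_S+b_S,\quad n_S\in\Z,\quad b_S\in(-\tfrac12,\tfrac12],\qquad
d_S=\sum_{S':\,\hat{S'}=S}b_{S'}-b_S .
$$
Since $\beta$ is additive, $d_S\in\Z$. Therefore
$|d_S|\le d_S^2\le5\big(b_S^2+\sum_{\hat{S'}=S}b_{S'}^2\big)$, and
\begin{equation}\label{w}
\sum_{k\in\Z}\sum_{S\in\G_k}|d_S|\,\ell_k^{-2}\,\one_S\ \lesssim\ w
:=\sum_{k\in\Z}\sum_{S\in\G_k}b_S^2\,\ell_k^{-2}\,\one_{S^*}.
\end{equation}

\begin{lemma}\label{lem-w}
We have $\Ex\,w(x)\lesssim W_B(x)$ for almost every $x$.
\end{lemma}

\begin{proof}
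Let $x$ be such that $A$ is integrable on $[x,y]$ for almost every $y$. Number the
vertices $v_1,\dots,v_4$, $v_5=v_1$ of each $S\in\G_k$ counterclockwise, so that
$h_{k,i}=v_{i+1}-v_i$ is the image under $\ell_kR$ of a fixed unit vector. The
integrals over the segments $[x,v_i]$ cancel, so almost surely
$\beta(S)=\sum_i\beta(T(x,v_i,v_{i+1}))$. Hence
$$
b_S^2\le4\sum_{i=1}^4\dz{\beta(T(x,v_i,v_i+h_{k,i}))}^2 .
$$
If $x\in S^*$, then $|v_i-x|\le4\ell_k$. By \eqref{uniform},
$$
\Ex\,w(x)\le4\sum_{i=1}^4\sum_{k\in\Z}\Ex\,F(h_{k,i}),\qquad
F(h)=|h|^{-4}\int_{|y-x|\le4|h|}\dz{\beta(T(x,y,y+h))}^2\,dy .
$$
By the choice of $s$ and $R$ we have
$\sum_k\Ex F(h_{k,i})=(2\pi\log2)^{-1}\int F(h)|h|^{-2}dh$. Finally, put $z=y+h$
and note that $|y-x|^2+|z-x|^2\le41|h|^2$ on the domain of integration.
\end{proof}

\subsection{Decomposition of the field}
Fix a smooth function $\eta(r)$ which vanishes near $0$ and equals $\pi/2$ for
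$r\ge\frac13$. In polar coordinates define
$$
H=(\cos\eta,\ e^{i\theta}\sin\eta)\in\C^2,\qquad\Gamma=\sin^2\!\eta\ \nabla\theta,
\qquad\sigma=\frac1{2\pi}\curl\Gamma .
$$
These functions are smooth and bounded, $|H|=1$ and $\int\sigma\,dx=1$. Both
$\sigma$ and $\nabla_\Gamma H$ vanish for $r\ge\frac13$. Since
$\bar H\cdot\partial_jH=i\Gamma_j$, we have
\begin{equation}\label{horizontal}
(\partial_j-i\Gamma_j)H\perp H\quad\text{in }\C^2,\qquad j=1,2 .
\end{equation}
For a square $S$ and $\xi=(x-c_S)/\ell_S$ we put $H_S(x)=H(\xi)$,
$\Gamma_S(x)=\ell_S^{-1}\Gamma(\xi)$ and $\sigma_S(x)=\ell_S^{-2}\sigma(\xi)$.

Let $e\in\{\pm1\}^2$. Outside $\ball_2$ the field
$\Gamma(x)-\frac12\Gamma(\frac x2-\frac e4)$ has zero curl and zero circulation,
so it is a gradient there. Subtracting a gradient we obtain
$\psi_e\in C_0^\infty(\ball_3;\R^2)$ with
$$
\curl\psi_e(x)=2\pi\Big(\sigma(x)-\tfrac14\sigma\big(\tfrac x2-\tfrac e4\big)\Big).
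$$
As $\sigma$ is radial, we can arrange that $\psi_{-e}(x)=-\psi_e(-x)$. Then
$\psi^0=\frac14\sum_e\psi_e$ is odd and has integral zero. Set
$$
\psi_S(x)=\ell_S^{-1}R\,\psi_{e(S)}(R^{-1}\xi),\qquad
\psi^0_S(x)=\ell_S^{-1}R\,\psi^0(R^{-1}\xi).
$$
These fields are supported in $S^*$, and
$\curl\psi_S=2\pi(\sigma_S-\sigma_{\hat S})$. For integers $J<K$ we define
$$
a=\sum_{J\le k<K}\ \sum_{S\in\G_k}b_S\psi_S,\qquad
B_k=2\pi\sum_{S\in\G_k}b_S\sigma_S .
$$
The $k$-th term of $a$ has curl $B_k-B_{k+1}-2\pi\sum_{S\in\G_{k+1}}d_S\sigma_S$.
Summation gives
\begin{equation}\label{decomp}
B_J=\curl a+B_K+2\pi\sum_{J<k\le K}\ \sum_{S\in\G_k}d_S\sigma_S .
\end{equation}
The next two lemmas bound $a$ uniformly in $J$ and $K$.

\begin{lemma}\label{lem-bessel}
Let $S\mapsto\lambda_S$ be a non-random bounded real Borel function on the set of
all squares, which vanishes unless $S^*$ meets a fixed compact set. Then, with
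sums over $S\in\G_k$, $J\le k<K$,
$$
\Ex\,\Big\|\sum\lambda_S\psi_S\Big\|_2^2\lesssim\Ex\sum\lambda_S^2 .
$$
\end{lemma}

\begin{proof}
Put $\Lambda_k^2=\sum_{S\in\G_k}\lambda_S^2$ and
$M_k=\sum_{S\in\G_k}\lambda_S(\psi_S-\psi_S^0)$. Then $M_k$ is
$\mathfrak F_{k+1}$-measurable and $\Ex[M_k|\mathfrak F_k]=0$. The discs $S^*$ of
one generation have bounded overlap. Hence
$$
\Ex\Big\|\sum_kM_k\Big\|_2^2=\sum_k\Ex\|M_k\|_2^2\lesssim\Ex\sum_k\Lambda_k^2 .
$$
Next let $S\in\G_k$ and $S'\in\G_j$ with $k\le j$. Since $\psi^0_S$ has integral
zero,
$$
\Big|\int\psi_S^0\cdot\psi_{S'}^0\,dx\Big|
\lesssim\ell_k\,\|\psi_S^0\|_1\|\nabla\psi_{S'}^0\|_\infty\lesssim4^{k-j}.
$$
For fixed $S$ this integral is non-zero for $O(1)$ squares $S'$. For fixed $S'$ it
is non-zero for $O(4^{j-k})$ squares $S$. By the Cauchy-Schwarz inequality,
\[
\Big\|\sum\lambda_S\psi_S^0\Big\|_2^2\lesssim\sum_{k\le j}2^{k-j}\Lambda_k\Lambda_j
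\lesssim\sum_k\Lambda_k^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-weighted}
If $0\le f\in d(\E_B)$ has compact support, then
$$
\Ex\int f^2\big(|a|^2+w\big)\,dx\lesssim\E_B[f].
$$
\end{lemma}

\begin{proof}
Let $E_n$ and $G_n$ be as in \eqref{levels}. Call a square $S$ {\it $n$-good} if
$|S^*\cap G_n|\ge\frac12|S^*|$. Write $a=a_n'+a_n''$, where $a_n'$ contains the
terms with $n$-good squares. By Lemma \ref{lem-bessel},
\begin{equation}\label{good}
\Ex\int_{E_n}f^2|a_n'|^2dx\lesssim4^n\,\Ex\!\!\sum_{S\ n\text{-good}}\!\!b_S^2
\lesssim4^n\,\Ex\int_{G_n}w\,dx\lesssim\Ex\int_{G_n}f^2w\,dx .
\end{equation}
Let $g$ be the Hardy-Littlewood maximal function of $|\nabla f|$. For almost every
$x$ and all $t>0$ we have the standard bound, cf.~\cite[Sec.~4.5]{eg},
$$
t^{-2}\int_{\ball(x,t)}|f(y)-f(x)|\,dy\lesssim
\int_{\ball(x,t)}\frac{|\nabla f(y)|}{|x-y|}\,dy\lesssim t\,g(x).
$$
Suppose that $x\in E_n\cap S^*$ and that $S$ is not $n$-good. Then
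$|f-f(x)|\ge2^{n-1}$ on half of $S^*$, and $S^*\subset\ball(x,6\ell_S)$. It
follows that $\ell_S^{-1}\lesssim2^{-n}g(x)$. We have
$|b_S\psi_S|\lesssim\ell_S^{-1}$, and $x$ lies in $O(1)$ discs $S^*$ of each
generation. Summing a geometric series we obtain $f|a_n''|\lesssim g$ on $E_n$.

We combine this with \eqref{good} and sum over $n$. Since
$\|g\|_2\lesssim\|\nabla f\|_2$,
$$
\Ex\int f^2|a|^2dx\lesssim\|\nabla f\|_2^2+\Ex\int f^2w\,dx .
$$
Lemma \ref{lem-w} completes the proof.
\end{proof}

It remains to relate $B_J$ to $B$.

\begin{lemma}\label{lem-approx}
Let $D$ be a disc. There are random fields $Y_J\in L^1(D;\R^2)$ such that
$\Ex\|Y_J\|_{L^1(D)}\to0$ as $J\to-\infty$ and
\begin{equation}\label{approx}
\curl(A-Y_J)=B_J+2\pi\sum_{S\in\G_J}n_S\,\delta_{c_S}\qquad\text{in }D .
\end{equation}
\end{lemma}

\begin{proof}
All sums in this proof run over the squares $S\in\G_J$ which meet $D$. For $J\le0$
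these lie in a fixed disc $D'$.

Let $\Pi_JA$ be the Whitney interpolation of $A$, which is defined as follows. In
coordinates in which $S=[0,\ell_J)^2$, its first component on $S$ is the affine
function of $x_2$ whose value on each horizontal side is the mean of $A_1$ over
that side. Its second component is defined in the same way from the vertical
sides. Tangential components agree across the sides, and therefore
$\curl\Pi_JA=2\pi\sum\beta(S)\ell_J^{-2}\one_S$ in $D$. By \eqref{uniform},
$$
\Ex\Big[\|\Pi_JA\|_{L^1(D)}+\ell_J\sum|\beta(S)|\Big]
\lesssim\Ex\sum\ell_J\int_{\partial S}|A|\,ds\lesssim\|A\|_{L^1(D')}.
$$
For smooth $A$, both $\|\Pi_JA-A\|_{L^1(D)}$ and $\ell_J\sum|\beta(S)|$ are
$O(2^J)$, uniformly in the grid. By linearity and density, their expectations tend
to zero for every $A\in L^1_\loc$.

If $g$ is bounded, compactly supported and $\int g\,dx=1$, then $\delta_0-g$ is
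the curl of the integrable field $(-x_2,x_1)\int_1^\infty g(tx)\,t\,dt$. By
scaling, there are fields $Z_S$ and $Z_S'$ with $L^1$ norms $\lesssim\ell_J$ and
$$
\curl Z_S=\ell_J^{-2}\one_S-\delta_{c_S},\qquad\curl Z_S'=\ell_J^{-2}\one_S-\sigma_S .
$$
Since $|n_S|+|b_S|\le3|\beta(S)|$, the field
$Y_J=A-\Pi_JA+2\pi\sum(n_SZ_S+b_SZ_S')$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm-comp}(2)}
\begin{proof}
Assume first that $f\ne0$ is bounded and has compact support in an open disc $D$.
Fix $K$ so large that $2^K>\operatorname{diam}D$ and
$4^{-K}\|f\|_2^2\le\|\nabla f\|_2^2$. By Lemma \ref{lem-weighted} and the Markov
inequality, for each $J<K$ we can choose a grid for which
\begin{equation}\label{choice}
\int f^2(|a|^2+w)\,dx\lesssim\E_B[f]\qquad\text{and}\qquad
\|Y_J\|_{L^1(D)}\le3\,\Ex\|Y_J\|_{L^1(D)}.
\end{equation}
Extend $Y_J$ by zero and put $A_J=A-Y_J$. Then $\|A_J-A\|_1\to0$ as $J\to-\infty$.

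{\it Step 1: a unit vector field.} In this step we consider only squares which
meet $D$, so all sums and products are finite. Let
$$
a^*=\sum_{S\in\G_K}b_S\Gamma_S,\qquad
\Gamma^*=\sum_{J<k\le K}\sum_{S\in\G_k}d_S\Gamma_S,\qquad
H^*=\bigotimes_{J<k\le K}\ \bigotimes_{S\in\G_k}H_S^{\otimes d_S}.
$$
Here $H_S^{\otimes d}$ means $\bar H_S^{\otimes|d|}$ if $d<0$, and $1$ if $d=0$.
The first sum has at most four terms, so $|a^*|\lesssim2^{-K}$. The function $H^*$
is smooth and takes values in the unit sphere of some $\C^m$. By
\eqref{horizontal} and its complex conjugate, the terms in the Leibniz expansion
of $\nabla_{\Gamma^*}H^*$ are mutually orthogonal. Thus \eqref{w} gives
$$
|\nabla_{\Gamma^*}H^*|^2=\sum|d_S|\,|\nabla_{\Gamma_S}H_S|^2\lesssim w .
$$
Let $\theta_S$ be the polar angle about $c_S$. Its pointwise gradient is locally
integrable and has curl $2\pi\delta_{c_S}$. By \eqref{decomp} and \eqref{approx},
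the integrable field
$$
A_J-a-a^*-\Gamma^*-\sum_{S\in\G_J}n_S\nabla\theta_S
$$
has zero curl in $D$. Hence it equals $\nabla\varphi$ for a real
$\varphi\in W^{1,1}_\loc(D)$. The function
$$
U=e^{i\varphi}\Big(\prod_{S\in\G_J}e^{in_S\theta_S}\Big)H^*\ \in W^{1,1}_\loc(D;\C^m)
$$
satisfies $|U|=1$ and $|\nabla_{A_J}U|\le|a+a^*|+|\nabla_{\Gamma^*}H^*|$. From
\eqref{choice} and the choice of $K$ we get
\begin{equation}\label{U}
\int_Df^2|\nabla_{A_J}U|^2dx\lesssim\E_B[f].
\end{equation}

{\it Step 2: reduction to two components.} We average over projections, as in the
method of \cite{hl}. Let $L$ be a $2\times m$ matrix of independent standard
complex Gaussian variables. If $\zeta\in\C^m$ is a unit vector, then $|L\zeta|^2$
has density $te^{-t}$, so $\Ex|L\zeta|^{-2}=1$. Write $y\in\C^m$ as
$\alpha\zeta+y'$ with $y'\perp\zeta$. Then $Ly'$ is centered and independent of
$L\zeta$. Hence
$$
\Ex\,\frac{|Ly|^2}{|L\zeta|^2}=|\alpha|^2+2|y'|^2\le2|y|^2 .
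$$
By \eqref{U} and the Fubini theorem there is a matrix $L$ such that $v=LU$ is
non-zero almost everywhere and
$\int_Df^2|\nabla_{A_J}v|^2|v|^{-2}dx\lesssim\E_B[f]$. By \eqref{chain} the
functions $fP_\eps(v)$ belong to $d(Q_{A_J})$, and
$Q_{A_J}[fP_\eps(v)]\lesssim\E_B[f]$.

{\it Step 3: passage to the limit.} We let $\eps\to0$ and apply Lemma
\ref{lem-compact}. This gives a $\C^2$-valued $u^J\in d(Q_{A_J})$ with $|u^J|=f$
and $Q_{A_J}[u^J]\lesssim\E_B[f]$. We apply the lemma again as $J\to-\infty$ and
obtain $u=(u_1,u_2)\in d(Q_A)$ with $|u|=f$ and $Q_A[u]\lesssim\E_B[f]$.

For general $f$ let $f_j=\chi(\cdot/j)\min\{f,j\}$, where $\chi\in C_0^\infty$,
$0\le\chi\le1$ and $\chi=1$ near $0$. Then $f_j\le f$, $f_j\to f$ almost
everywhere and $\E_B[f_j]\to\E_B[f]$. A third application of Lemma
\ref{lem-compact} completes the proof.
\end{proof}

\begin{remark}\label{rem-two}
One function does not suffice. Let $A=\delta^{-1}\Gamma(\cdot/\delta)$ with
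$\delta<1$, and fix $0\le f\in C_0^\infty$ with $f=1$ on $\ball_1$. Part (1),
applied to the components of $fH(\cdot/\delta)$, shows that $\E_B[f]$ is bounded
uniformly in $\delta$. A scalar $u\in d(Q_A)$ with $|u|=f$ belongs to
$H^1(\ball_1;\Sph^1)$, so it has degree zero on almost every circle $|x|=r<1$.
Since $\beta(r)=1$ for $r>\delta$, we get $Q_A[u]\ge2\pi\log(1/\delta)$.
\end{remark}

\section{\bf Hardy weights}\label{sec-weights}

\subsection{Proofs of Theorems \ref{thm-hardy} and \ref{thm-all}}

\begin{proof}[\bf Proof of Theorem \ref{thm-all}]
Theorem \ref{thm-comp}(1) gives $h_2\lesssim h_1$. Since
$\E_B[\,|f|\,]\le\E_B[f]$, it is enough to consider $f\ge0$ in the definition of
$h_2$. With $u_1,u_2$ as in Theorem \ref{thm-comp}(2),
$$
h_1\int\rho f^2dx=h_1\int\rho\,\big(|u_1|^2+|u_2|^2\big)dx\le Q_A[u_1]+Q_A[u_2]\lesssim\E_B[f].
$$
Thus $h_1\lesssim h_2$. Clearly $h_2\le h_3$. The reverse bound is Maz'ya's
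argument \cite{mazya}. The function $f_n=\min\{1,(2^{1-n}f-1)_+\}\in d(\E_B)$
equals $1$ on $E_n$. Moreover, $\sum_n4^n|\nabla f_n|^2=4|\nabla f|^2$ and
$\sum_n4^nf_n^2\lesssim f^2$. Therefore
\[
h_3\int\rho f^2dx\le\sum_n4^{n+1}\capa_B(E_n)\le\sum_n4^{n+1}\E_B[f_n]\lesssim\E_B[f].\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-log}
For $f\in d(\E_B)$ and almost every $r>0$,
\begin{equation}\label{log}
\gamma_B\int\rho_0|f|^2dx\lesssim\E_B[f],\qquad
\gamma_B\int_0^{2\pi}|f(r,\theta)|^2d\theta\lesssim(1+|\log r|)\,\E_B[f].
\end{equation}
\end{lemma}

\begin{proof}
In the variables $t=\log r$ and $\theta$ we have
$\rho_0\,dx=(1+t^2)^{-1}dt\,d\theta$ and
$\|\nabla f\|_2^2=\iint(|\partial_tf|^2+|\partial_\theta f|^2)\,dt\,d\theta$. Let
$m(t)$ be the angular mean of $f$ and $g=f-m$. Then
$\iint|g|^2\le\iint|\partial_\theta f|^2$. The one-dimensional Hardy inequality
gives $\int|m(t)-m(0)|^2t^{-2}dt\le4\int|m'|^2dt$. Hence
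\begin{equation}\label{log1}
\int\rho_0|f-m(0)|^2dx\lesssim\|\nabla f\|_2^2 .
\end{equation}
We also have $\int|g(t,\theta)|^2d\theta\le\iint(|g|^2+|\partial_tg|^2)$ and
$|m(t)-m(0)|^2\le|t|\int|m'|^2$. Hence
\begin{equation}\label{log2}
\int_0^{2\pi}|f-m(0)|^2d\theta\lesssim(1+|t|)\|\nabla f\|_2^2 .
\end{equation}
We integrate $|m(0)|^2\le2|f|^2+2|f-m(0)|^2$ against $\min\{W_B,\rho_0\}$ and use
\eqref{log1}. This gives $\gamma_B|m(0)|^2\lesssim\E_B[f]$. Since
$\gamma_B\le\int\rho_0\,dx=2\pi^2$, both bounds now follow from \eqref{log1} and
\eqref{log2}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-hardy}]
The terms $W_B$ and $\gamma_B\rho_0$ in \eqref{hardy} are controlled by Theorem
\ref{thm-comp}(1) and Lemma \ref{lem-log}. The remaining term is that of
\cite{lw}, and their argument applies in our setting. Indeed, for almost every $r$
the function $u(r,\cdot)$ is absolutely continuous and the angular component
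$A_\theta(r,\cdot)$ is integrable. We expand the periodic function
$u\exp(-i\int_0^\theta(rA_\theta-\beta(r))\,d\theta')$ in a Fourier series and
obtain
\begin{equation}\label{LW}
\int_0^{2\pi}|(\partial_\theta-irA_\theta)u|^2d\theta\ge\dz{\beta(r)}^2\int_0^{2\pi}|u|^2d\theta .
\end{equation}
This proves \eqref{hardy}.

Next, $\gamma_B=0$ means that $W_B=0$ almost everywhere. In that case logarithmic
cut-off functions show that $\capa_B(\ball_R)=0$ for all $R$. By Theorem
\ref{thm-all}, every Hardy weight then vanishes.

Finally let $B$ be a Radon measure. Then $\gamma_B=0$ if and only if
$B(T)\in2\pi\Z$ for almost every triangle $T$. This holds for
$B=2\pi\sum n_p\delta_p$. Conversely, suppose that it holds. Shrinking such
triangles to a point $p$ in their interior, we find $B(\{p\})\in2\pi\Z$. So the
atoms of $B$ form a locally finite set, and the non-atomic part $B'$ also
satisfies $B'(T)\in2\pi\Z$ for almost every $T$. In a given disc all sufficiently
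small triangles have $|B'|(T)<2\pi$, so almost all of them have $B'(T)=0$. By the
Fubini theorem, for each $R$ there are non-degenerate triangles $T_j$ shrinking to
$0$ with $B'(x+T_j)=0$ for almost every $x\in\ball_R$. Since
$B'(\cdot+T_j)/|T_j|\to B'$ as distributions, $B'=0$.
\end{proof}

The hypothesis of the following corollary holds for all fields considered in
\cite{kr}, by elliptic regularity in the Coulomb gauge.

\begin{corollary}\label{cor-opt}
Suppose that $B$ has a vector potential in
$L^1_\loc(\R^2)\cap L^2_\loc(\R^2\setminus\{0\})$. If \eqref{generic} holds with
$h=1$, then the essential lower limits of $\rho/(\rho_0+W_B)$ as $x\to0$ and as
$|x|\to\infty$ are bounded by an absolute constant.
\end{corollary}

\begin{proof}
We have $W_B\in L^1_\loc(\R^2\setminus\{0\})$. To see this, apply \eqref{strong}
to a cut-off of that potential for small triangles, and use $\dz\cdot\le\frac12$
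for the others. By Theorem \ref{thm-all}, $C\E_B[f]\ge\int\rho|f|^2dx$ with an
absolute $C$. Suppose that $\rho\ge C(\rho_0+W_B)$ almost everywhere in a
punctured neighborhood $\Omega$ of zero or of infinity. Then
$\|\nabla f\|_2^2\ge\int\rho_0|f|^2dx$ for all $f\in C_0^\infty(\Omega)$. Take
$f=g(|\log r|/\lambda)$ on $\Omega$, with $g\in C_0^\infty(0,\infty)$, and let
$\lambda\to\infty$. We get $\int|g'|^2dt\ge\int|g|^2t^{-2}dt$ for all such $g$.
This is false, as the sharp constant in the last inequality is $\frac14$.
\end{proof}

\subsection{Examples}\label{sec-examples}

\subsubsection*{Example 1}
For a constant field, scaling in \eqref{W} gives $W_B=c_0|B|$. For the
Aharonov-Bohm field $B=2\pi\mu\delta_0$ we have
$\dz{\beta(T)}=\dz\mu\one_T(0)$, and therefore $W_B=c_1\dz\mu^2/r^2$. Here
$c_0,c_1\in(0,\infty)$ are absolute constants.

\subsubsection*{Example 2}
Suppose that $B$ is a function on $\R^2\setminus\{0\}$ with
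$|B|\le Mr^{-2}\eps(r)$, where $\eps(r)=(1+|\log r|)^{-1}$. Then
\begin{equation}\label{ex2}
\Big|\sqrt{W_B}-\sqrt{c_1}\ \frac{\dz{\beta(r)}}r\Big|\lesssim M\sqrt{\rho_0}\qquad\text{a.e.}
\end{equation}
This covers the two singular fields in \cite[Sec.~3.3]{kr}. By Corollary
\ref{cor-opt}, the weights found there are optimal for these fields.

To prove \eqref{ex2}, let $T=T(x,y,z)$ and
$q(T)=|\dz{\beta(T)}-\one_T(0)\dz{\beta(r)}|$. By the triangle inequality in
$L^2(\tau^{-6}dy\,dz)$ it suffices to show that
$\iint q^2\tau^{-6}dy\,dz\lesssim M^2\eps(r)^2r^{-2}$.

If $\tau\le r/2$, then $0\notin T$ and $q\lesssim M\eps(r)\tau^2r^{-2}$, which
gives a contribution of the required size. If $\tau>r/2$, let
$\delta=\dist(0,\partial T)\le r$. The function $\one_T-\one_T(0)\one_{\ball_r}$
vanishes outside the annulus with radii $\delta$ and $3\tau$. The Stokes theorem
and the bound $\eps(t)\le\eps(r)(1+|\log(t/r)|)$ give
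$$
q\le M\int_\delta^{3\tau}\eps(t)\,\frac{dt}t\le M\eps(r)\big(1+\log(3\tau/\delta)\big)^2 .
$$
By scaling, the integral of $(1+\log(3\tau/\delta))^4\tau^{-6}$ over $\tau>r/2$ is
a constant times $r^{-2}$. The constant is finite, because
$2\tau\delta\ge\min\{|x\times y|,|y\times z|,|z\times x|\}$, so that the
singularities are only logarithmic.

\subsubsection*{Example 3}
In general $\beta(r)$ does not determine the admissible singularity at the origin.
Let $1<\alpha<2$, and for $n\ge1$ put
$$
m_n=n^{-\alpha},\qquad p_n=(e^{-n},0),\qquad R_n=\tfrac14e^{-n},\qquad\delta_n=R_ne^{-1/m_n}.
$$
Consider the field
$$
B(x)=\frac{\one_{\{r<1/e\}}}{r^2|\log r|^3}+2\pi\sum_{n\ge1}\frac{m_n}{\delta_n^2}
\Big[\sigma\Big(\frac{x-p_n}{\delta_n}\Big)-\sigma\Big(\frac{x+p_n}{\delta_n}\Big)\Big].
$$
It is integrable, compactly supported and bounded away from the origin. The sum is
odd, so $\beta(r)=\frac12|\log r|^{-2}$ for $r<1/e$. Thus \cite[Thm.~1.7]{kr}
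applies and gives a weight comparable to $\rho_0$. We claim that the much larger
function $r^{-2}|\log r|^{-\alpha}$, restricted to a neighborhood of zero, is a
Hardy weight.

The disc $\ball(p_n,R_n)$ lies in the annulus
$\Omega_n=\{|\log r+n|<\frac12\}$. For large $n$ and $\delta_n<t<R_n$, the flux
through $\ball(p_n,t)$ divided by $2\pi$ belongs to $[m_n,\frac12]$. We apply
\eqref{LW} on circles about $p_n$. In the variable $\log(R_n/t)$ we then use the
elementary bound $\int_0^{1/m}(|g'|^2+m^2|g|^2)\gtrsim m|g(0)|^2$. With $f=|u|$
this gives
$$
\int_{\Omega_n}|\nabla_Au|^2dx\gtrsim\int_{\Omega_n}|\nabla f|^2dx
+\frac{m_n}{R_n}\int_{\partial\ball(p_n,R_n)}f^2ds\gtrsim m_n\int_{\Omega_n}\frac{f^2}{r^2}\,dx .
$$
The last step is a Poincar\'e inequality, whose constant is independent of $n$ by
scaling. Summation over $n$ proves the claim.

\section{\bf Eigenvalues of magnetic Schr\"odinger operators}\label{sec-eigen}

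Let $V\ge0$ be measurable and let $q$ be one of the forms $Q_A$, $\E_B$. We denote
by $N(q-V)$ the supremum of the dimensions of the finite-dimensional subspaces of
$d(q)$ on which $q[u]<\int V|u|^2dx$ for all $u\ne0$. When $Q_A-V$ is closed and
semibounded, $N(Q_A-V)$ is the dimension of the negative spectral subspace of
$(i\nabla+A)^2-V$.

Eigenvalue bounds can be transferred from $-\Delta$ to $(i\nabla+A)^2$ by
semigroup domination, see \cite{frank}. Theorem \ref{thm-comp} gives a direct
comparison, which keeps the effect of the field and holds in both directions.

\begin{theorem}\label{thm-count}
There is an absolute constant $C$ such that
$$
N(Q_A-V)\le3\,N(\E_B-CV)\qquad\text{and}\qquad N(\E_B-V)\le3\,N(Q_A-CV).
$$
In particular, $N(Q_A-V)\le3\,N(-\Delta-CV)$.
\end{theorem}

\begin{proof}
Let $X\subset d(Q_A)$ be a subspace of dimension $n\geq 1$ on which
$Q_A[u]<\int V|u|^2dx$ for $u\neq0$. By monotone convergence and compactness of
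the unit sphere of $X$, we may assume that $V$ is bounded. Choose a basis
$u_1,\dots,u_n$ of $X$ which is orthonormal in $L^2(V dx)$, and put
$F=(\sum_j|u_j|^2)^{1/2}$. By Theorem \ref{thm-comp}(1),
$\E_B[F]\le\sum_j\E_B[\,|u_j|\,]\lesssim n$. By part (2) there is a $\C^2$-valued
$v\in d(Q_A)$ with $|v|=F$ and $Q_A[v]\le C_1n$, where $C_1$ is absolute. The
non-negative form
$$
p[u]=\int_{\{F>0\}}\frac{|u|^2}{F^2}\,|\nabla_Av|^2dx
$$
on $X$ has trace $\sum_jp[u_j]\le C_1n$. So at most $n/3$ of its eigenvalues
exceed $3C_1$. Hence $p[u]\le3C_1\int V|u|^2dx$ on a subspace $X'$ with
$\dim X'\ge2n/3$.

Define $\iota u=u\bar v/F$ where $F>0$, and $\iota u=0$ elsewhere. The map $\iota$
is linear and $|\iota u|=|u|$ for $u\in X$. We have
$$
\nabla\big(u\,\overline{P_\eps(v)}\big)=(\nabla_Au)\,\overline{P_\eps(v)}+u\,\overline{\nabla_AP_\eps(v)} .
$$
Using \eqref{chain} and letting $\eps\to0$ we obtain $\iota u\in H^1$ and
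$\|\nabla\iota u\|_2^2\le2Q_A[u]+2p[u]$. Together with Theorem \ref{thm-comp}(1)
this gives
$$
\E_B[(\iota u)_1]+\E_B[(\iota u)_2]<C\int V|\iota u|^2dx,\qquad0\ne u\in X'.
$$
The negative index of a direct sum of two forms is the sum of their indices. Thus
$2n/3\le2N(\E_B-CV)$, which proves the first inequality.

For the second one we start from $X\subset d(\E_B)$, define $F$, $v$, $p$ and $X'$
in the same way, and put $\iota f=fv/F$. Now
$\nabla_A(fP_\eps(v))=(\nabla f)P_\eps(v)+f\nabla_AP_\eps(v)$. By \eqref{chain}
and Lemma \ref{lem-compact}, $\iota f\in d(Q_A)$ and
$Q_A[\iota f]\le2\E_B[f]+2p[f]$. We conclude as before.
\end{proof}

As an application we extend two known bounds to all fields with $\gamma_B>0$. Let
$\V(r)=\operatorname{ess\,sup}_\theta V(r,\theta)$, and for $a>1$ put
$$
I(V)=\int_0^\infty\V(r)(1+|\log r|)\,r\,dr,\qquad
[V]_a^a=\sup_{t>0}\ t^a\!\int_{\{\V>t\rho_0\}}\rho_0\,(1+|\log r|)\,dx .
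$$
Under regularity and decay conditions on $B$, and with constants depending on $B$,
the first bound below was proved in \cite{kov,bk} and the second in
\cite[Thm.~4.1]{kr}.

\begin{corollary}
If $\gamma_B>0$, then
$$
N(Q_A-V)\lesssim\gamma_B^{-1}I(V)\qquad\text{and}\qquad
N(Q_A-V)\le C_a\,\gamma_B^{-a}\,[V]_a^a ,
$$
where $C_a$ depends only on $a>1$.
\end{corollary}

\begin{proof}
By \cite{ckmw}, $N(-\Delta-V)\lesssim1+I(V)$ for radial $V\ge0$, and hence for all
$V\ge0$. Theorem \ref{thm-count} gives $N(Q_A-V)\lesssim1+I(V)$. By the second
bound in \eqref{log} and Theorem \ref{thm-comp}(1),
$\gamma_B\int V|u|^2dx\lesssim I(V)\,Q_A[u]$. So $N(Q_A-V)=0$ unless
$I(V)\gtrsim\gamma_B$. As $\gamma_B\le2\pi^2$, the first bound follows.

For the second we argue as in \cite{flr,kr}. By \eqref{hardy}, $Q_A\ge2s\rho_0$
with $s=c\gamma_B/2$. Hence $Q_A-V\ge\frac12Q_A-(\V-s\rho_0)_+$. We apply the
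first bound to the potential $2(\V-s\rho_0)_+$ and note that
\[
2\pi I\big((\V-s\rho_0)_+\big)=\int_s^\infty\!\!\int_{\{\V>t\rho_0\}}\rho_0(1+|\log r|)\,dx\,dt
\le\frac{s^{1-a}}{a-1}\,[V]_a^a .\qedhere
\]
\end{proof}

\end{document}
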